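\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\title{Schmidt's theorem for nonlinear differential equations \\ and \\ $p$-adic exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\ord}{ord}

\renewcommand{\vec}[1]{\mathbf{#1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}

\begin{document}

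\maketitle

\begin{abstract}
We prove the analogue of Schmidt's theorem on linear forms for power series solutions of polynomial differential systems of any order, under a condition on their reduction modulo a single prime. This is a partial solution of Kolchin's problem for several functions. For linear forms in monomials of bounded degree it covers most systems of large degree.
\end{abstract}

\section{Introduction}

Let $F_1,\ldots,F_d$ and $G_1,\ldots,G_n$ be complex polynomials in $Y=(Y_1,\ldots,Y_d)$. Take a solution $\vec y\in\C[[z]]^d$ of the system
\begin{equation} \label{eq:system}
  y_i'=F_i(y_1,\ldots,y_d),\qquad i=1,\ldots,d,
\end{equation}
and set $f_j=G_j(\vec y)$. A solution $f$ of any algebraic differential equation $\Phi(z,f,\ldots,f^{(r)})=0$ arises in this way as soon as $\partial\Phi/\partial f^{(r)}$ is nonzero on it at $z=0$. It suffices to take as unknowns $z,f,\ldots,f^{(r)}$ and the reciprocal of that partial derivative.

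We ask how large the order of vanishing at $z=0$ of a form
\begin{equation} \label{eq:form}
  R=P_1f_1+\ldots+P_nf_n
\end{equation}
with polynomial coefficients $P_j(z)$ can be. By linear algebra, there is always a nontrivial form with $\deg P_j\leq N_j$ and $\ord R\geq N_1+\ldots+N_n$, provided $n\geq2$. The following property says that one cannot do essentially better. We agree that $\deg0=0$.

\begin{definition} \label{def:tuple}
  A tuple of power series $f_1,\ldots,f_n$ has \emph{Schmidt's property} if for every $\e>0$ there is a $C$ such that
  \begin{equation} \label{eq:schmidt}
    \ord R\leq(1+\e)(\deg P_1+\ldots+\deg P_n)+C
  \end{equation}
  for all polynomials $P_1,\ldots,P_n$, not all zero.
\end{definition}

\begin{definition} \label{def:module}
  A $\C[z]$-submodule of $\C[[z]]$ has \emph{Schmidt's property} if this property is shared by all finite tuples of its elements that are linearly independent over $\C(z)$.
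\end{definition}

For the pair $1,f$ the inequality \eqref{eq:schmidt} is the analogue of Roth's theorem. In 1959 E.~Kolchin \cite{kolchin} proved a Liouville theorem for solutions of algebraic differential equations and raised the problem of improving it in the manner of Thue, Siegel and Roth. For several functions the problem is to decide whether every tuple of such solutions, linearly independent over $\C(z)$, has Schmidt's property. The answer is known to be positive for linear equations. We prove it for nonlinear systems of any order whose solution is nondegenerate modulo one prime. No integrability and no analytic continuation in the complex plane is assumed.

Section \ref{sec:known} recalls the earlier work and Section \ref{sec:results} states our theorems. In Sections \ref{sec:sums} and \ref{sec:solutions} we introduce a ring of $p$-adic exponential sums and show that it contains the solutions of \eqref{eq:system}. Section \ref{sec:restated} reduces our first two theorems to one statement about this ring, and Section \ref{sec:examples} checks their hypotheses for some classes of systems. Section \ref{sec:wronskians} compares Wronskians with exterior products, and Section \ref{sec:proof} completes the proof.

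We stress that Kolchin's problem is not solved here in full. Our method does not treat solutions at singular points, nor series that converge $p$-adically beyond the radius $p^{-1/(p-1)}$ for every $p$, such as those with integer Taylor coefficients. Also, one prime $p$ gives information in general only about polynomials of degree less than $p$ in the unknowns.

\section{Known approximation inequalities} \label{sec:known}

\subsection{Algebraic functions and linear equations}

S.~Uchiyama \cite{uchiyama} carried Roth's theorem over to algebraic power series in characteristic zero. D.~V.~Chudnovsky and G.~V.~Chudnovsky \cite{chudnovsky} and C.~Osgood \cite{osgood} proved the analogues of Roth's and Schmidt's theorems for solutions of linear differential equations over $\C(z)$. These are the results closest to ours. Their proofs use Wronskians. A particularly simple choice of the Wronskian was found by N.~Steinmetz \cite{steinmetz} in Nevanlinna theory and applied to function fields by J.~T.-Y.~Wang \cite{wang}. We use this choice in Section \ref{sec:proof}.

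\subsection{Nonlinear equations}

Kolchin's theorem gives
\[ \ord(P_1+P_2f)\leq c\max(\deg P_1,\deg P_2)+C \]
with $c$ depending on the equation. Multiplicity estimates, such as those of Yu.~Nesterenko \cite{nesterenko}, give linear bounds for several functions, again with a factor depending on the equation. For functions with branch points that can be continued outside a set of capacity zero, rational approximation is described by H.~Stahl's theory \cite{stahl}, whose relation to Roth's theorem is discussed in \cite{aptekarev}. A general solution of \eqref{eq:system} is not known to have such a continuation. We know of no published proof of \eqref{eq:schmidt} for a class of nonlinear systems that is not restricted by a special differential or analytic structure.

\section{Main results for polynomial systems} \label{sec:results}

Let $A\subset\C$ be a finitely generated ring containing the coefficients of all $F_i$, $G_j$ and the initial values $y_i(0)$. Then $f_j^{(k)}(0)\in A$ for all $k$. Let $\gp$ be a maximal ideal of $A$, let $p$ be the characteristic of the finite field $A/\gp$, and set $q=p^d$.

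\begin{theorem} \label{t:main}
  Suppose that the $n$ sequences
  \begin{equation} \label{eq:sequences}
    \big(f_j^{(kq)}(0)\bmod\gp\big)_{k\geq0},\qquad j=1,\ldots,n,
  \end{equation}
  are linearly independent over $A/\gp$. Then $f_1,\ldots,f_n$ are linearly independent over $\C(z)$, and the module $\C[z]f_1+\ldots+\C[z]f_n$ has Schmidt's property.
\end{theorem}

We shall see that the sequences \eqref{eq:sequences} satisfy a linear recurrence of order $q$. So for a given $\gp$ the hypothesis is checked by a finite computation. For the powers of one function it can be simplified.

\begin{theorem} \label{t:powers}
  Let $f=G(\vec y)$ with $G\in A[Y]$, and suppose that $f^{(k)}(0)\notin\gp$ for infinitely many $k$. Then $1,f,\ldots,f^{p-1}$ are linearly independent over $\C(z)$, and the $\C[z]$-module they generate has Schmidt's property.

  In particular, if such ideals $\gp$ exist for infinitely many $p$, the whole ring $\C[z,f]$ has Schmidt's property.
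\end{theorem}

The third theorem shows that the hypothesis of Theorem \ref{t:main} is the typical case.

\begin{theorem} \label{t:density}
  Fix positive integers $d$, $b$, $k$. Consider the systems \eqref{eq:system} with $\vec y(0)=0$ in which every $F_i$ has degree at most $k$ in each variable and integer coefficients bounded by $H$ in absolute value. Call a system \emph{exceptional} if the $\C[z]$-module generated by the monomials $y_1^{\alpha_1}\cdots y_d^{\alpha_d}$, $0\leq\alpha_i\leq b$, does not have Schmidt's property. As $H\to\infty$, the upper limit of the proportion of exceptional systems is at most
  \[ \prod_{\substack{p\text{ prime}\\ b<p\leq k+1}}\frac2p\,. \]
\end{theorem}

For fixed $b$ and $k\to\infty$ this product equals $e^{-(1+o(1))k}$. For autonomous first order equations there is no restriction on the degree.

\begin{corollary} \label{cor:autonomous}
  Let $F\in\C(Y)$ be a nonzero rational function of one variable, and write
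  \begin{equation} \label{eq:fractions}
    \frac1F=\frac{dU}{dY}+\sum_i\frac{r_i}{Y-a_i},\qquad U\in\C(Y),\quad r_i\neq0,
  \end{equation}
  with distinct $a_i$. Let $y'=F(y)$, $y(0)=y_0$, where $F(y_0)\neq0,\infty$ and $\sum_ir_i/(y_0-a_i)\neq0$. Then $\C[z,y]$ has Schmidt's property.
\end{corollary}

If the sum in \eqref{eq:fractions} is empty, $y$ is algebraic. Otherwise only finitely many $y_0$ are excluded.

As usual, \eqref{eq:schmidt} can be transferred to simultaneous approximation. Let $n\geq2$ and let $f_1=1,f_2,\ldots,f_n$ have Schmidt's property. If $Q_1,\ldots,Q_n$ are polynomials of degree at most $N$ with $Q_1(0)\neq0$, then
\[ \min_{2\leq j\leq n}\ord(Q_1f_j-Q_j)\leq(1+\e)\frac{n}{n-1}\,N+C. \]
Indeed, counting unknowns gives a nontrivial relation $\sum_jP_jQ_j=0$ with $\deg P_j\leq N/(n-1)$, and then $Q_1R=\sum_jP_j(Q_1f_j-Q_j)$.

\section{Exponential sums with overconvergent coefficients} \label{sec:sums}

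Let $\Omega$ be an algebraically closed field of characteristic zero, complete with respect to a non-Archimedean absolute value with $|p|=1/p$. We assume that this absolute value takes all positive real values. Denote by $\cO$ its valuation ring, by $\gm$ the maximal ideal, and by a bar the reduction modulo $\gm$. For a finite tuple $x$ we write $|x|=\max_i|x_i|$.

For $u=\sum_ku_kz^k\in\Omega[[z]]$ and $r>0$ set $|u|_r=\sup_k|u_k|r^k$. This norm is multiplicative on the series for which it is finite. It is non-decreasing in $r$ and satisfies
\begin{equation} \label{eq:convex}
  |u'|_r\leq r^{-1}|u|_r,\qquad |u|_r^2\leq|u|_{re^{-s}}\,|u|_{re^{s}}\quad(s>0).
\end{equation}
Set $\omega=p^{-1/(p-1)}$. Legendre's formula gives
\begin{equation} \label{eq:factorial}
  \omega^k\leq|k!|\leq p(k+1)\,\omega^k.
\end{equation}
Hence $|e^{\nu z}|_r=1$ for $\nu\in\cO$ and $r\leq\omega$.

\begin{definition}
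  We call a series \emph{overconvergent} if its radius of convergence exceeds $\omega$, and denote the ring of such series by $\cA$. We denote by $\cE$ the ring of finite sums $\sum_\nu h_\nu e^{\nu z}$ with $\nu\in\cO$ and $h_\nu\in\cA$.
\end{definition}

If $\nu\in\gm$, then $e^{\nu z}$ is a unit of $\cA$. So the module $\cA e^{\nu z}$ depends only on $\bar\nu$, and we may always assume that the exponents in a sum have distinct reductions. By \eqref{eq:factorial}, the derivatives $h^{(l)}(0)$ of any $h\in\cA$ tend to zero.

\begin{lemma} \label{l:cancellation}
  Let $R=\sum_{\nu\in S}h_\nu e^{\nu z}$, where the elements of the finite set $S\subset\cO$ have distinct reductions and the $h_\nu\in\cA$ are not all zero. Set $H=\max_{\nu,l}|h_\nu^{(l)}(0)|$, and let $l_0$ be an integer such that $|h_\nu^{(l)}(0)|<H$ for all $\nu$ and all $l\geq l_0$. Then $|R^{(k)}(0)|=H$ for some $k<l_0\cdot\#S$.
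\end{lemma}

\begin{proof}
  We may assume $H=1$. The reduction of $R^{(k)}(0)$ is
  \[ \sum_{\nu\in S}\sum_{l<l_0}\overline{h_\nu^{(l)}(0)}\binom kl\bar\nu^{\,k-l}. \]
  The sequences $k\mapsto\binom kl\bar\nu^{\,k-l}$ are linearly independent, since so are their generating functions $X^l(1-\bar\nu X)^{-l-1}$. Thus the reduced sequence is nonzero. It satisfies the linear recurrence with characteristic polynomial $\prod_{\nu\in S}(X-\bar\nu)^{l_0}$, so one of its first $l_0\cdot\#S$ terms is nonzero.
\end{proof}

\begin{corollary} \label{cor:graded}
  The ring $\cE$ is the direct sum of the modules $\cA e^{\nu z}$, $\bar\nu\in\cO/\gm$. It is thus graded by the additive group of $\cO/\gm$.
\end{corollary}

In particular, series $f_j=\sum_{\nu\in S}a_{j\nu}e^{\nu z}$, $j=1,\ldots,n$, are linearly independent over $\cA$ if and only if the matrix $(a_{j\nu})$ has a nonzero minor of order $n$. For such series the form \eqref{eq:form} cannot be small near the radius $\omega$.

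\begin{proposition} \label{prop:lower}
  Let $f_1,\ldots,f_n\in\cE$ be linearly independent over $\cA$. There is a $c>0$ with the following property. If $N\geq1$ and the polynomials $P_j\in\Omega[z]$ satisfy $\deg P_j\leq N$ and $\max_j|P_j|_\omega=1$, then the form \eqref{eq:form} satisfies
  \[ |R|_r\geq c/N\qquad\text{for }\ r=\omega e^{-1/N}. \]
\end{proposition}

\begin{proof}
  The implied constants below depend only on $f_1,\ldots,f_n$. We have $R=\sum_\nu h_\nu e^{\nu z}$ with $h_\nu=\sum_jP_ja_{j\nu}$. Let $\delta$ be a nonzero minor of $(a_{j\nu})$ of order $n$. By Cramer's rule, each $\delta P_j$ is a linear combination of the $h_\nu$ with fixed coefficients in $\cA$. Therefore $\max_\nu|h_\nu|_\omega\gg1$. By \eqref{eq:factorial}, the number $H$ of Lemma \ref{l:cancellation} satisfies $H\gg1$.

  Choose $\rho>\omega$ such that all $|a_{j\nu}|_\rho$ are finite. Then $|h_\nu|_\rho\ll(\rho/\omega)^N$, and \eqref{eq:factorial} gives
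  \[ |h_\nu^{(l)}(0)|\ll(l+1)(\omega/\rho)^{l-N}. \]
  So Lemma \ref{l:cancellation} applies with $l_0\ll N$, and there is a $k\ll N$ with $|R^{(k)}(0)|\gg1$. For this $k$,
  \[ |R|_r\geq\frac{|R^{(k)}(0)|}{|k!|}\,\omega^ke^{-k/N}\gg\frac1N\,. \qedhere \]
\end{proof}

\section{Solutions of polynomial systems as exponential sums} \label{sec:solutions}

The next Proposition rests on the fact that $p$-th powers are constants modulo $p$, which also underlies the theory of $p$-curvature \cite{katz}. The congruences in its proof are of the kind known as Kummer's congruences for Hurwitz series (see \cite{carlitz}).

\begin{proposition} \label{prop:decomposition}
  Let $F_1,\ldots,F_d\in\cO[Y]$, and let $\vec y$ be a solution of \eqref{eq:system} with $\vec y(0)\in\cO^d$. There is a set $S\subset\cO$ of at most $q=p^d$ elements with distinct reductions, such that for every $G\in\cO[Y]$ the series $f=G(\vec y)$ can be written as
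  \[ f=\sum_{\nu\in S}a_\nu e^{\nu z},\qquad a_\nu\in\cA,\quad a_\nu(0)\in\cO. \]
  Moreover,
  \begin{equation} \label{eq:decimated}
    f^{(kq)}(0)\equiv\sum_{\nu\in S}a_\nu(0)\,\nu^{kq}\pmod\gm\qquad\text{for all }\ k\geq0.
  \end{equation}
\end{proposition}

\begin{proof}
  After a translation we may assume $\vec y(0)=0$. Set $D=\sum_iF_i\,\partial/\partial Y_i$, so that $f^{(k)}(0)=(D^kG)(0)$. The derivation $D$ acts on the $q$-dimensional algebra $(\cO/\gm)[Y]/(Y_1^p,\ldots,Y_d^p)$. Lift its characteristic polynomial to
  \[ \chi(X)=\prod_{\nu\in S}(X-\nu)^{m_\nu},\qquad 1\leq m_\nu\leq q, \]
  where the $\nu\in\cO$ have distinct reductions. Applying the Cayley--Hamilton theorem to the finitely many monomials of degree less than $p$ in each variable, we find a $\varpi\in\gm$ with $|\varpi|^2\geq|p|$ such that $\chi(D)$ sends all of them into the ideal
  \[ I=(\varpi,Y_1^p,\ldots,Y_d^p)\subset\cO[Y]. \]
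  Since $D\varpi=0$ and $DY_i^p\in p\,\cO[Y]$, the derivation $D$ sends each generator of $I$ into $I^2$. In particular, it preserves all powers of $I$, and $\chi(D)\cO[Y]\subset I$. If $\Pi$ is a product of $t$ generators of $I$ and $Q\in\cO[Y]$, then $D(\Pi Q)\equiv\Pi\,DQ$ modulo $I^{t+1}$. Hence $\chi(D)I^t\subset I^{t+1}$, and so
  \[ \chi(D)^tG\in I^t\qquad\text{for all }\ t\geq0. \]

  Define an $\cO$-linear map $\ell:\cO[X]\to\cO$ by $\ell(X^k)=f^{(k)}(0)$. We have just shown that $|\ell|\leq|\varpi|^t$ on the ideal $(\chi^t)$. Therefore $\ell$ extends by continuity to
  \[ \varprojlim_t\ \cO[X]/(\chi^t)=\prod_{\nu\in S}\cO[[X-\nu]]. \]
  The equality here is the Chinese remainder theorem, which applies because the differences of distinct elements of $S$ are units. Let $b_{\nu,l}$ be the value of $\ell$ at the element equal to $(X-\nu)^l$ in the factor $\nu$ and to zero in the other factors. This element is divisible by $\chi^{\lfloor l/m_\nu\rfloor}$, whence
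  \begin{equation} \label{eq:decay}
    |b_{\nu,l}|\leq|\varpi|^{\lfloor l/q\rfloor}.
  \end{equation}
  Expanding $X^k$ in each factor we get
  \begin{equation} \label{eq:expansion}
    f^{(k)}(0)=\sum_{\nu\in S}\sum_{l=0}^k\binom kl\nu^{k-l}b_{\nu,l}.
  \end{equation}
  This means that $f=\sum_\nu a_\nu e^{\nu z}$ with $a_\nu=\sum_lb_{\nu,l}z^l/l!$. By \eqref{eq:factorial} and \eqref{eq:decay}, the radius of convergence of $a_\nu$ is at least $\omega|\varpi|^{-1/q}>\omega$.

  Finally, $b_{\nu,l}\in\gm$ for $l\geq q$, and $p$ divides $\binom{kq}{l}$ for $0<l<q$. So \eqref{eq:expansion} implies \eqref{eq:decimated}.
\end{proof}

\section{Main results in terms of exponential sums} \label{sec:restated}

Theorems \ref{t:main} and \ref{t:powers} are consequences of the following statement, in which no differential equation appears.

\begin{theorem} \label{t:sums}
  If $f_1,\ldots,f_n\in\cE$ are linearly independent over $\cA$, then they have Schmidt's property, with the $P_j$ ranging over $\Omega[z]$.
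\end{theorem}

We prove it in Section \ref{sec:proof}. Note that its hypothesis passes to any tuple $T(f_1,\ldots,f_n)^\intercal$, where $T$ is a matrix over $\Omega[z]$ whose rows are linearly independent over $\Omega(z)$. Indeed, such a matrix has a nonzero maximal minor, so its rows are also linearly independent over $\cA$.

Now let $A$ and $\gp$ be as in Section \ref{sec:results}. The Noetherian local domain $A_\gp$ is dominated by a discrete valuation ring of its fraction field \cite[Tag 00PH]{stacks}. Extending the valuation to $\C$, we embed $\C$ in a field $\Omega$ as in Section \ref{sec:sums} so that $A\subset\cO$ and $A\cap\gm=\gp$. By the preceding remark, it remains to check that the series in Theorems \ref{t:main} and \ref{t:powers} are linearly independent over $\cA$.

\begin{proof}[Proof of Theorem \ref{t:main}]
  Write $f_j=\sum_{\nu\in S}a_{j\nu}e^{\nu z}$ by Proposition \ref{prop:decomposition}. By \eqref{eq:decimated}, a linear relation between the rows of the reduction of the matrix $(a_{j\nu}(0))$ would give the same relation between the sequences \eqref{eq:sequences}. But these remain independent over any extension of $A/\gp$. So $(a_{j\nu})$ has a minor of order $n$ that does not vanish at $z=0$.
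\end{proof}

\begin{proof}[Proof of Theorem \ref{t:powers}]
  By Proposition \ref{prop:decomposition} we have $f\in\cE$. Since $f^{(k)}(0)$ does not tend to zero, $f\notin\cA$. Thus $f$ has a nonzero homogeneous component of some degree $\bar\nu\neq0$. Choose a homomorphism $\psi$ from the additive group of $\cO/\gm$ to the $p$-th roots of unity in $\Omega$ with $\psi(\bar\nu)\neq1$. By Corollary \ref{cor:graded}, multiplication by $\psi(\bar\mu)$ in each degree $\bar\mu$ defines an automorphism $\sigma$ of the $\cA$-algebra $\cE$. The elements $f,\sigma f,\ldots,\sigma^{p-1}f$ of the domain $\cE$ are distinct, and a polynomial over $\cA$ vanishing at $f$ vanishes at all of them. So if its degree is less than $p$, it is zero.
\end{proof}

\begin{remark}
  The last proof uses only that $f\notin\cA$. So the conclusion holds whenever the radius of convergence of $f$ over $\Omega$ is exactly $p^{-1/(p-1)}$.
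\end{remark}

\section{Systems satisfying the hypotheses} \label{sec:examples}

Denote by $\mathcal H_p$ the ring of sequences $(u_k)_{k\geq0}$ in $\F_p$ with the product $(uv)_k=\sum_l\binom klu_lv_{k-l}$. The shift $\partial$ is a derivation of $\mathcal H_p$. Sending a series to the sequence of its derivatives at zero modulo $p$, when these are $p$-integral rationals, respects products and differentiation.

\begin{proof}[Proof of Theorem \ref{t:density}]
  Fix a prime $p$ with $b<p\leq k+1$, and set
  \[ B=\F_p[Y]/(Y_1^p,\ldots,Y_d^p). \]
  A system defines the derivation $D=\sum_iF_i\,\partial/\partial Y_i$ of $B$. There are $p^{dq}$ derivations of $B$. Since $k\geq p-1$, they are asymptotically equidistributed as $H\to\infty$, and independently so for different primes. It suffices to show that at least the proportion $1-2/p$ of them come only from non-exceptional systems.

  For $c=(c_0,\ldots,c_{d-1})\in\F_p^d$ with $c_0\neq0$ set $\chi_c(X)=X^q-\sum_ic_iX^{p^i}$. The operator $\chi_c(\partial)$ is a derivation, so its kernel $K_c$ is a subring of $\mathcal H_p$ stable under $\partial$. Keeping the first $q$ terms of a sequence identifies $K_c$ with a quotient ring of $\mathcal H_p$. This quotient is isomorphic to $B$, with $Y_i$ corresponding to the sequence whose only nonzero term is a $1$ in the place $p^{i-1}$.

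  Each ring isomorphism $\varphi:B\to K_c$ gives a derivation $D=\varphi^{-1}\partial\varphi$. The pair $(c,\varphi)$ is determined by $D$, because $\varphi(G)=((D^lG)(0))_{l\geq0}$ and $\chi_c$ is the minimal polynomial of $D$. An automorphism of $B$ is given by any $d$ elements of the maximal ideal with independent linear parts, so there are $\#\mathrm{GL}_d(\F_p)\cdot p^{d(q-1-d)}$ automorphisms. The derivations obtained thus make up the proportion
  \[ \frac{(p-1)p^{d-1}\cdot\#\mathrm{GL}_d(\F_p)\cdot p^{d(q-1-d)}}{p^{dq}}
     =\Big(1-\frac1p\Big)\prod_{i=1}^d(1-p^{-i})\geq1-\frac2p\,. \]

  Suppose a system reduces to one of them. Then the sequences of derivatives of the monomials $y_1^{\alpha_1}\cdots y_d^{\alpha_d}$, $0\leq\alpha_i<p$, form a basis of $K_c$. As $c_0\neq0$, the polynomial $\chi_c$ has distinct roots $\nu$, and each element of $K_c$ has the form $l\mapsto\sum_\nu\beta_\nu\nu^l$. The numbers $\nu^q$ are also distinct, so such a sequence is zero if it vanishes at all multiples of $q$. Hence these monomials satisfy the hypothesis of Theorem \ref{t:main}, and the system is not exceptional.
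\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:autonomous}]
  Adjoining as a new unknown the reciprocal of the denominator of $F$, evaluated at $y$, we get a polynomial system. Set $u_i=Y-a_i$ and $\kappa=F(y_0)\sum_ir_i/(y_0-a_i)$. Choose $A$ so that it contains the data of this system and all $r_i$, $a_i$, so that $F^{\pm1}$, $U$, $u_i^{-1}$ expand in $A[[Y-y_0]]$, and so that $\kappa$ is a unit. There is a homomorphism from $A$ to a number field. Using the primes that split there, we obtain homomorphisms $A\to\F_p$ for infinitely many $p$. Fix one of them.

  Consider the derivation $D=F\,d/dY$ of $\F_p[[Y-y_0]]$. Its power $D^p$ is a derivation commuting with $D$, so $D^p=cD$ with $Dc=0$. By \eqref{eq:fractions},
  \[ 1=DU+\sum_ir_i\,\frac{Du_i}{u_i}\,. \]
  Apply $D^{p-1}$ to this equality and use Jacobson's identity $D^{p-1}(Du/u)=D^pu/u-(Du/u)^p$. We get $0=c-\sum_ir_i(F/u_i)^p$. Hence $c(y_0)=\kappa\neq0$ in $\F_p$, and
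  \[ y^{(1+l(p-1))}(0)\equiv\kappa^lF(y_0)\neq0\qquad\text{for all }\ l\geq0. \]
  It remains to apply Theorem \ref{t:powers}.
\end{proof}

\begin{remark}
  As an example of higher order, take the Lorenz system
  \[ y_1'=10(y_2-y_1),\qquad y_2'=28y_1-y_2-y_1y_3,\qquad y_3'=y_1y_2-\tfrac83y_3 \]
  with odd integers as initial values. In $\mathcal H_2$ we have $y_1=1$, $\partial y_2=y_2+y_3$, $\partial y_3=y_2$ and $y_2^2=y_3^2=1$, whence $\partial(y_2y_3)=y_2y_3$. The derivatives of $1,y_2,y_3,y_2y_3$ of orders $0,8,16,24$ are therefore congruent modulo $2$ to
  \[ (1,0,0,0),\quad(1,1,0,1),\quad(1,0,1,1),\quad(1,1,1,1). \]
  These vectors are linearly independent, so $1,y_2,y_3,y_2y_3$ have Schmidt's property.
\end{remark}

\section{Wronskians and exterior products} \label{sec:wronskians}

Let $u_1,\ldots,u_m$ be rows over $\Omega$, either finite or with entries tending to zero, equipped with the sup-norm. We denote by $|u_1\wedge\ldots\wedge u_m|$ the largest absolute value of a minor of order $m$ of the matrix they form. A series with radius of convergence greater than $r$ is identified with the row $(u_k\lambda^k)_{k\geq0}$, where $|\lambda|=r$, and the corresponding quantity is denoted by $|u_1\wedge\ldots\wedge u_m|_r$. Call the rows \emph{orthonormal} if $|\sum_ix_iu_i|=|x|$ for all $x\in\Omega^m$.

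\begin{lemma} \label{l:cramer}
  Let $u_1,\ldots,u_m$ be linearly independent, and set $\Delta=|u_1\wedge\ldots\wedge u_m|$.

  \textup{(a)} The rows $u_i$ are obtained from orthonormal rows by applying a square matrix $T$ with $|\det T|=\Delta$.

  \textup{(b)} If $|\sum_ix_iu_i|\geq\delta|x|$ for all $x$, then $\Delta\geq\delta^m$.

  \textup{(c)} For each row $w$ there are $c_i\in\Omega$ such that
  \[ \Big|w-\sum_ic_iu_i\Big|\leq\frac{|u_1\wedge\ldots\wedge u_m\wedge w|}{\Delta}\,,\qquad
     |c_i|\leq\frac{|u_1\wedge\ldots\wedge w\wedge\ldots\wedge u_m|}{\Delta}\,, \]
  where $w$ replaces $u_i$ in the last product.
\end{lemma}

\begin{proof}
  Let $T$ be a submatrix of order $m$ with $|\det T|=\Delta$. By Cramer's rule, applying $T^{-1}$ to the rows $u_i$ gives a matrix over $\cO$ that contains the identity matrix. This proves (a). Under the assumption of (b) we have $|xT|\geq\delta|x|$, so the entries of $T^{-1}$ are at most $\delta^{-1}$ in absolute value, and (b) follows. For (c), choose the $c_i$ so that $w-\sum_ic_iu_i$ vanishes in the columns of $T$. Up to sign, each $c_i$ and each remaining entry of this difference is then a minor of the indicated family divided by $\det T$.
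\end{proof}

Denote by $W(u_1,\ldots,u_m)$ the Wronskian. The following estimate is close to the $p$-adic bounds of B.~Dwork and P.~Robba \cite{dwork_robba}. We give a direct proof.

\begin{proposition} \label{prop:wronskian}
  If $K\geq1$ and $u_1,\ldots,u_m\in\Omega[z]$ have degree at most $K$, then for all $r>0$
  \[ |W(u_1,\ldots,u_m)|_r\geq(2^mK)^{-m^2}\,r^{-m(m-1)/2}\,|u_1\wedge\ldots\wedge u_m|_r. \]
\end{proposition}

\begin{proof}
  Rescaling $z$, we may assume $r=1$. Let first $u,v$ be orthonormal polynomials of degree at most $K$, and let us show that
  \begin{equation} \label{eq:two}
    |uv'-u'v|_1\geq1/K.
  \end{equation}
  Choose $a\in\cO$ with $|u(a)|=1$, and set $g=v-v(a)u/u(a)$. The polynomial $\bar g$ is nonzero and vanishes at $\bar a$ to some order $k$ with $1\leq k\leq K$. Since $u$ is a unit of $\cO[[z-a]]$, the coefficient of $(z-a)^k$ in $g/u$ is a unit of $\cO$. So $(g/u)'=(uv'-u'v)/u^2$ has a coefficient of absolute value $|k|\geq1/K$. On the other hand, all its coefficients are bounded by $|uv'-u'v|_1$. This proves \eqref{eq:two}.

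  We now use induction on $m$, the case $m=1$ being trivial. By Lemma \ref{l:cramer}(a) we may assume that $u_1,\ldots,u_m$ are orthonormal. The polynomials $w_i=u_1u_i'-u_1'u_i$, $2\leq i\leq m$, have degree at most $2K$. By \eqref{eq:two} they satisfy $|\sum_ix_iw_i|_1\geq|x|/K$, so Lemma \ref{l:cramer}(b) gives $|w_2\wedge\ldots\wedge w_m|_1\geq K^{-(m-1)}$. Since
  \[ W(u_1,\ldots,u_m)=u_1^{2-m}\,W(w_2,\ldots,w_m), \]
  the induction hypothesis yields
  \[ |W(u_1,\ldots,u_m)|_1\geq(2^mK)^{-(m-1)^2}K^{-(m-1)}\geq(2^mK)^{-m^2}. \qedhere \]
\end{proof}

\section{Proof of Theorem \ref{t:sums}} \label{sec:proof}

We shall estimate one Wronskian at three nearby radii and contradict the convexity inequality in \eqref{eq:convex}. The functions entering it may be nearly dependent, so its order has to be chosen at a gap between successive minima. Passing to an exterior power at such a gap is a device from Schmidt's proof of the subspace theorem \cite{schmidt}. Following products of successive minima along a one-parameter family of norms comes from parametric geometry of numbers \cite{schmidt_summerer}, where they are measured in exterior powers, as in \cite{german}.

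Suppose that \eqref{eq:schmidt} fails for some $\e>0$. By Proposition \ref{prop:lower} a nontrivial form is nonzero. So there are forms \eqref{eq:form} with arbitrarily large finite $M=\ord R$ such that
\begin{equation} \label{eq:contrary}
  \Sigma=\deg P_1+\ldots+\deg P_n<\frac{M}{1+\e}\,.
\end{equation}
We normalize them by $\max_j|P_j|_\omega=1$. Fix $\eta\in(0,1/2)$ with
\begin{equation} \label{eq:eta}
  \frac{1+\e/2}{1+\e}+\frac{2\eta}{1-\eta}<1.
\end{equation}
From now on $M$ is large, and the implied constants depend only on $f_1,\ldots,f_n$, $\e$ and $\eta$. Set $r_0=\omega e^{-1/M}$. Proposition \ref{prop:lower} with $N=M$ gives
\begin{equation} \label{eq:R_large}
  |R|_{r_0}\gg1/M.
\end{equation}

\subsection{The auxiliary functions}

Write $f_j=\sum_{\nu\in S}a_{j\nu}e^{\nu z}$. Let $V_t$ be the $\Omega$-span of the monomials of degree at most $t$ in the finitely many series $a_{j\nu}e^{\nu z}$. Then $V_t\subset V_{t+1}$ and $f_jV_t\subset V_{t+1}$. Since $\dim V_t$ grows at most polynomially, we can fix a $t$ for which $L=\dim V_{t+1}$ and $L'=\dim V_t$ satisfy
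\begin{equation} \label{eq:folner}
  L\leq(1+\e/2)L'.
\end{equation}
Fix a basis $v_1,\ldots,v_L$ of $V_{t+1}$ consisting of constant multiples of monomials, such that $|v_i|_\omega\leq1$ and $v_1,\ldots,v_{L'}$ is a basis of $V_t$. We have
\[ v_i=\alpha_ie^{\mu_iz},\qquad\alpha_i\in\cA,\quad\mu_i\in\cO. \]
Fix $\rho>\omega$ such that all $|\alpha_i|_\rho$ are finite. Our auxiliary functions are the $nL$ series $v_iP_j$. They satisfy $|v_iP_j|_\omega\leq1$.

\subsection{Choice of the exterior power}

For $1\leq m\leq nL$ let $\Delta_m$ be the maximum of $|u_1\wedge\ldots\wedge u_m|_{r_0}$ over the $m$-element subfamilies of the family $(v_iP_j)$. Set $\Delta_0=1$ and $\Delta_{nL+1}=0$. One of the $nL+1$ disjoint intervals
\[ \big(\eta^{l+1}\sqrt M,\ \eta^l\sqrt M\big),\qquad l=0,\ldots,nL, \]
contains none of the numbers $-\ln\Delta_1,\ldots,-\ln\Delta_{nL}$. Denote it by $(\eta\tau,\tau)$, and let $m$ be the largest index with $-\ln\Delta_m\leq\eta\tau$. Then
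\begin{equation} \label{eq:gap}
  \sqrt M\ll\tau\leq\sqrt M,\qquad\Delta_m\geq e^{-\eta\tau},\qquad\Delta_{m+1}\leq e^{-\tau}.
\end{equation}
Let $u_1,\ldots,u_m$ be a subfamily at which $\Delta_m$ is attained, and set $W=W(u_1,\ldots,u_m)$. Set also
\[ s=\frac{(1-\eta)\tau}{M}\,,\qquad r_-=r_0e^{-s},\qquad r_+=r_0e^{s}. \]
Since $s\to0$ as $M\to\infty$, all three radii lie in $[\omega/2,\rho]$.

By Lemma \ref{l:cramer}(c) and the maximality of $\Delta_m$, each $v_iP_j$ lies within the distance $\Delta_{m+1}/\Delta_m\leq e^{-sM}$ of the $\cO$-span of $u_1,\ldots,u_m$, with respect to $|\cdot|_{r_0}$. For $i\leq L'$ the series $v_iR=\sum_j(v_if_j)P_j$ is a linear combination of the auxiliary functions with fixed coefficients. Therefore,
\begin{equation} \label{eq:near}
  v_iR=R_i+\xi_i,\qquad R_i=\sum_{k=1}^mc_{ik}u_k,\qquad|\xi_i|_{r_0}\ll e^{-sM}\qquad(i\leq L').
\end{equation}
By \eqref{eq:R_large} and multiplicativity, for all $x\in\Omega^{L'}$ we have
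\[ \Big|\sum_ix_iv_iR\Big|_{r_0}\geq\Big|\sum_ix_iv_i\Big|_{\omega/2}|R|_{r_0}\gg\frac{|x|}{M}\,. \]
As $sM\gg\sqrt M$, the terms $\xi_i$ do not affect this bound. Since $|u_k|_{r_0}\leq1$, the matrix $c=(c_{ik})$ satisfies
\[ |xc|\geq\Big|\sum_ix_iR_i\Big|_{r_0}\gg\frac{|x|}{M}\,. \]
In particular, $m\geq L'$. By Lemma \ref{l:cramer}(b), after renumbering the $u_k$ we may assume that
\begin{equation} \label{eq:minor}
  \gamma=\det(c_{ik})_{i,k\leq L'}\qquad\text{satisfies}\qquad|\gamma|\gg M^{-L'}.
\end{equation}

\subsection{The three radii}

\emph{The inner radius.} Since $\ord R=M$ and $|R|_\omega\ll1$, we have $|v_iR|_{r_-}\ll e^{-sM}$. Together with \eqref{eq:near} this gives $|R_i|_{r_-}\ll e^{-sM}$. Now
\[ \gamma W=W(R_1,\ldots,R_{L'},u_{L'+1},\ldots,u_m), \]
so \eqref{eq:convex} and \eqref{eq:minor} imply
\begin{equation} \label{eq:inner}
  |W|_{r_-}\ll M^{L'}e^{-sML'}.
\end{equation}

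\emph{The middle radius.} Truncate the series $u_k$ at the degree $K=M^2$. As $|u_k|_\omega\leq1$, the discarded parts have norm at most $e^{-M}$ at the radius $r_0$. So the truncation changes the Wronskian and the minors defining the exterior product by $O(e^{-M})$ at this radius. By \eqref{eq:gap} this is negligible in comparison with $M^{-2m^2}\Delta_m$. Applying Proposition \ref{prop:wronskian} to the truncations, we get
\begin{equation} \label{eq:middle}
  |W|_{r_0}\gg M^{-2m^2}e^{-\eta\tau}.
\end{equation}

\emph{The outer radius.} The series $W$ need not converge at $r_+$, but it does after an exponential is divided out. Write $u_k=\widehat u_ke^{\theta_kz}$, where $\widehat u_k=\alpha_iP_j$ and $\theta_k=\mu_i$ for the corresponding pair $(i,j)$. Then
\[ W=e^{(\theta_1+\ldots+\theta_m)z}\,\widehat W,\qquad
   \widehat W=\det\Big(\Big(\frac{d}{dz}+\theta_k\Big)^{l}\widehat u_k\Big)_{0\leq l<m,\ 1\leq k\leq m}. \]
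We have $|\alpha_i|_{r_+}\ll1$, and $|P_j|_{r_+}\leq e^{s\deg P_j}$ because $r_+\leq\omega e^s$. Each index $j$ occurs for at most $L$ values of $k$. Hence
\begin{equation} \label{eq:outer}
  |\widehat W|_{r_+}\ll e^{sL\Sigma}.
\end{equation}

\subsection{Conclusion}

For $r\leq\omega$ we have $|\widehat W|_r=|W|_r$. By \eqref{eq:convex},
\[ |\widehat W|_{r_0}^2\leq|\widehat W|_{r_-}|\widehat W|_{r_+}. \]
Substituting \eqref{eq:inner}, \eqref{eq:middle}, \eqref{eq:outer} and taking logarithms, we obtain
\[ sML'\leq sL\Sigma+2\eta\tau+O(\ln M). \]
Divide this by $sML'=(1-\eta)\tau L'$. In view of \eqref{eq:contrary}, \eqref{eq:folner} and \eqref{eq:gap},
\[ 1\leq\frac{1+\e/2}{1+\e}+\frac{2\eta}{1-\eta}+O\Big(\frac{\ln M}{\sqrt M}\Big). \]
For large $M$ this contradicts \eqref{eq:eta}. Theorem \ref{t:sums} is proved, and with it all the statements of Section \ref{sec:results}. \qed

\begin{thebibliography}{99}

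\bibitem{aptekarev}
A.~I.~Aptekarev, M.~L.~Yattselev, \emph{The Gonchar--Chudnovskies conjecture and a functional analogue of the Thue--Siegel--Roth theorem}, Trans. Moscow Math. Soc. \textbf{83} (2022), 251--268.

\bibitem{carlitz}
L.~Carlitz, \emph{Some properties of Hurwitz series}, Duke Math. J. \textbf{16} (1949), 285--295.

\bibitem{chudnovsky}
D.~V.~Chudnovsky, G.~V.~Chudnovsky, \emph{Rational approximations to solutions of linear differential equations}, Proc. Nat. Acad. Sci. USA \textbf{80} (1983), 5158--5162.

\bibitem{dwork_robba}
B.~Dwork, P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980), 559--577.

\bibitem{german}
O.~N.~German, \emph{Intermediate Diophantine exponents and parametric geometry of numbers}, Acta Arith. \textbf{154} (2012), 79--101.

\bibitem{katz}
N.~M.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972), 1--118.

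\bibitem{kolchin}
E.~R.~Kolchin, \emph{Rational approximation to solutions of algebraic differential equations}, Proc. Amer. Math. Soc. \textbf{10} (1959), 238--244.

\bibitem{nesterenko}
Yu.~V.~Nesterenko, \emph{Estimates for the number of zeros of functions of certain classes}, Acta Arith. \textbf{53} (1989), 29--46.

\bibitem{osgood}
C.~F.~Osgood, \emph{Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory \textbf{21} (1985), 347--389.

\bibitem{schmidt}
W.~M.~Schmidt, \emph{Diophantine approximation}, Lecture Notes in Math. \textbf{785}, Springer, 1980.

\bibitem{schmidt_summerer}
W.~M.~Schmidt, L.~Summerer, \emph{Parametric geometry of numbers and applications}, Acta Arith. \textbf{140} (2009), 67--91.

\bibitem{stacks}
\emph{The Stacks Project}, \texttt{https://stacks.math.columbia.edu}.

\bibitem{stahl}
H.~Stahl, \emph{The convergence of Pad\'e approximants to functions with branch points}, J. Approx. Theory \textbf{91} (1997), 139--204.

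\bibitem{steinmetz}
N.~Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. \textbf{368} (1986), 134--141.

\bibitem{uchiyama}
S.~Uchiyama, \emph{Rational approximations to algebraic functions}, J. Fac. Sci. Hokkaido Univ. Ser. I \textbf{15} (1961), 173--192.

\bibitem{wang}
J.~T.-Y.~Wang, \emph{An effective Roth's theorem for function fields}, Rocky Mountain J. Math. \textbf{26} (1996), 1225--1234.

\end{thebibliography}

\end{document}
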